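# Optimal Barvinok decompositions and the exponent of lattice-point counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barvinok's algorithm counts the lattice points of a $d$-dimensional rational simplex with $L$-bit data in time $L^{O(d\log d)}$. We give an algorithm that runs in time $L^{d-1+o(1)}$ for each fixed $d\ge2$. The exponent $d-1$ is optimal under the Strong Exponential Time Hypothesis, and the problem is W[1]-hard in $d$. Unconditionally, we decompose every simplicial cone into a number of unimodular cones that is optimal up to a factor depending only on $d$. For cones of index $\Delta$, the worst-case number is $\Theta_d((\log\Delta)^{d-1})$. We deduce corresponding bounds for Sylvester's denumerant and for the highest Ehrhart coefficients.

## 1. Introduction

### Previous results

Barvinok [B1] proved that lattice points in rational polytopes of fixed dimension can be counted in polynomial time. His main step replaces a simplicial cone of index $\Delta$ by a signed sum of $d$ cones of index at most $\Delta^{1-1/d}$. Iterating it gives $O_d((\log\Delta)^{\kappa_d})$ unimodular cones, where
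$$\kappa_d=\frac{\ln d}{\ln\frac{d}{d-1}}\sim d\ln d .$$
Related recursions occur for modular symbols [AR], for Dedekind sums [GS], and in the recent algorithm of Xin and Zhang [XZ].

The best general bound for counting has remained $L^{O(d\log d)}$; see the account in [DDHSW]. Deciding whether a lattice point exists, by contrast, takes time $f(d)L^{O(1)}$ [Le].

The same decomposition underlies the computation of the $k+1$ highest Ehrhart coefficients of a simplex of arbitrary dimension. This is possible in polynomial time for fixed $k$, by work of Barvinok [B2], of Baldoni, Berline and Vergne [BBV], and of the latter authors with De Loera and Köppe [BBDKV].

To my knowledge, it was not known for either problem whether the exponent of $L$ must grow with the parameter.

### New results

For a rational polyhedron $P$, let $S(P;z)$ be the rational function $\sum_{y\in P\cap\mathbb Z^d}z^y$. Its *length* $\operatorname{len}(P)$ is the least number of terms in a formula
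$$S(P;z)=\sum_j \alpha_j\frac{z^{a_j}}{(1-z^{b_{j1}})\cdots(1-z^{b_{jk_j}})},\tag{1}$$
where $\alpha_j\in\mathbb C$, $a_j\in\mathbb Z^d$, $b_{jk}\in\mathbb Z^d\setminus\{0\}$ and $k_j\le d$. The denominators need not be unimodular, and the sizes of the data are unrestricted.

**Theorem A.** Let $d\ge2$. Let $C$ be the cone generated by a basis $v_1,\dots,v_d\in\mathbb Z^d$ of $\mathbb R^d$, put $\Delta=|\det(v_1,\dots,v_d)|$, and let $x\in\mathbb Q^d$.

1. The construction of Section 2 writes $S(x+C;z)$ as a signed sum of $O_d((1+\log\Delta)^{d-1})$ generating functions of unimodular cones.
2. For every $C$ and $x$, it uses $O_d(\operatorname{len}(x+C))$ terms.
3. For every large prime $\Delta$, there is a cone of index $\Delta$ with $\operatorname{len}(x+C)=\Omega_d((\log\Delta)^{d-1})$ for all $x$.

**Theorem B.** Fix $d\ge2$. The lattice points of a polytope in $\mathbb R^d$, given by $m$ inequalities with $L$-bit integer coefficients, can be counted deterministically in $\operatorname{poly}(m)\,L^{d-1+o(1)}$ bit operations.

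The Strong Exponential Time Hypothesis (SETH) [IP] says that for every $\varepsilon>0$ there is a $w$ such that $w$-SAT on $u$ variables cannot be solved in time $O(2^{(1-\varepsilon)u})$. The weaker hypothesis ETH says that 3-SAT requires time $2^{\Omega(u)}$.

**Theorem C.** Consider counting the lattice points of a $d$-simplex given by $d+1$ inequalities with $L$-bit integer coefficients.

1. Under SETH, there is no algorithm with running time $O(L^{d-1-\varepsilon})$, for any $d\ge3$ and $\varepsilon>0$.
2. The problem is W[1]-hard in $d$ under fixed-parameter Turing reductions. Under ETH, it has no algorithm with running time $f(d)L^{o(d)}$.

Section 6 treats denumerants and Ehrhart coefficients. I have not optimized the factors that depend only on $d$.

### Origins of the methods

We keep Barvinok's use of Minkowski's theorem, but replace his recursion by a single Sperner-type labelling of a grid of boxes. Dyadic boxes and totally real fields also give the upper and lower bounds for the number of vertices of integer hulls [CHKM, BHL]. The relation between lattice-point discrepancy and diagonal orbits of lattices is developed by Skriganov [Sk]. The algorithm uses the compression of Frank and Tardos [FT]. The number fields in Section 5 are of the type introduced by Ankeny, Brauer and Chowla [ABC]. Nguyen and Pak [NP] earlier used continued fractions to encode hard problems in fixed dimension.

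### Conventions and standard facts

Unless stated otherwise, constants in $O,\ll,\asymp$ depend only on $d$, and do so computably. Logarithms are binary, and $\|\cdot\|$ is the largest absolute value of an entry. We count bit operations on a random-access machine and write $O^*(X)$ for $X\cdot L^{o(1)}$.

We use three known facts.

**(F1)** [BP] The map $P\mapsto S(P;z)$ is a valuation that vanishes on polyhedra containing lines. Duality preserves linear relations among indicator functions of closed cones. Hence a relation $[C^*]=\sum\pm[K_i]$ modulo lower-dimensional cones gives $S(x+C;z)=\sum\pm S(x+K_i^*;z)$. Also, by Brion's theorem, $S(P;z)$ is the sum of the generating functions of the vertex cones of $P$.

**(F2)** [B1] A simplicial cone with integer generators of determinant $O(1)$ is, modulo lower-dimensional cones, a signed sum of $O(1)$ unimodular cones. Their generators are linear combinations of the original ones with coefficients $O(1)$.

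**(F3)** [ER, NSV] In fixed dimension, a lattice basis with $b$-bit rational entries can be reduced in time $b^{1+o(1)}$. Here *reduced* means that the lengths of the basis vectors are within constant factors of the successive minima. This also yields all shortest vectors.

## 2. The decomposition

Let $V$ be the matrix with columns $v_1,\dots,v_d$, so that $C^*=\{w:V^Tw\ge0\}$. Put
$$\ell=\lfloor\log\Delta\rfloor+1,\qquad \Sigma=\Big\{t\in\mathbb R_{\ge0}^d:\sum_s t_s=\ell\Big\}.$$
For $t\in\mathbb Z^d$ with coordinate sum $\ell$, put
$$A_t=\operatorname{diag}(2^{-t_1},\dots,2^{-t_d})\,V^T .$$
Then $\frac12\le|\det A_t|<1$.

The *label* $w(t)$ is the nonzero $w\in\mathbb Z^d$ that minimizes $\|A_tw\|$. Ties are broken by taking $V^Tw$ lexicographically largest. Minkowski's theorem gives $\|A_tw(t)\|<1$.

Call $t\in\Sigma\cap\mathbb Z^d$ *thick* if $\|A_tw(t)\|\ge1/(4d)$. Let $\tau(C)$ be the number of thick points, so that $\tau(C)=O(\ell^{d-1})$.

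If $t$ is thick, Minkowski's second theorem shows that $A_t\mathbb Z^d$ has a basis of norm $O(1)$. Every nonzero vector of the dual lattice pairs to a nonzero integer with some vector of this basis. Therefore
$$\|A_t^{-T}u\|\gg1\qquad(t\text{ thick},\ u\in\mathbb Z^d\setminus\{0\}).\tag{2}$$

**Proposition 1.** There is a list of terms $(\pm,W,t)$, with $W\in GL_d(\mathbb Z)$, $t$ thick and $\|A_tW\|=O(1)$, in which each $t$ occurs $O(1)$ times, such that for every $x\in\mathbb Q^d$
$$S(x+C;z)=\sum_{(\pm,W,t)}\pm\prod_{j=1}^d\frac{z^{\lceil\langle w_j,x\rangle\rceil u_j}}{1-z^{u_j}}.\tag{3}$$
Here $w_1,\dots,w_d$ are the columns of $W$, and $u_1,\dots,u_d$ is the dual basis.

*Proof.* In the coordinates $p_k=t_1+\dots+t_k$, the simplex $\Sigma$ is $\{0\le p_1\le\dots\le p_{d-1}\le\ell\}$. It is a union of cells of the standard triangulation of the unit cubes, obtained by ordering the fractional parts of the $p_k$. Two vertices of a cell differ by at most $1$ in each $t_s$.

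Call a cell $\sigma$ *active* if the labels of its $d$ vertices are linearly independent, and let $K_\sigma$ be the cone they generate. We claim that
$$[C^*]=\sum_{\sigma\text{ active}}\pm[K_\sigma]\quad\text{modulo lower-dimensional cones}.\tag{4}$$

By the tie-breaking rule, every $V^Tw(t)$ is lexicographically positive. So for small $\epsilon>0$ the form $\kappa(w)=\sum_s\epsilon^s\langle w,v_s\rangle$ is positive on all labels of points of $\Sigma$. Put
$$H=\{\kappa=1\},\qquad H_s=H\cap v_s^\perp .$$
Define $g:\Sigma\to H$ by $g(t)=w(t)/\kappa(w(t))$ at integer points, extended affinely on each cell.

If $t_s=0$, the integer $\langle w(t),v_s\rangle$ has absolute value less than $1$, so it is zero. Thus $g$ maps the facet $\{t_s=0\}$ into $H_s$. There is an affine isomorphism $g_0:\Sigma\to C^*\cap H$ with the same property, and the linear homotopy from $g$ to $g_0$ retains it. Hence $g$ and $g_0$ have the same degree at every point outside $\bigcup_s H_s$. Computing both degrees at a generic point gives (4), with each sign the orientation of $g|_\sigma$ relative to $g_0$.

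Now let $\sigma$ be active, with label matrix $W_\sigma$. Let $t,t'$ be vertices of $\sigma$, and put $\lambda=\|A_tw(t)\|<1$. Then
$$\|A_tw(t')\|\le2\|A_{t'}w(t')\|\le2\|A_{t'}w(t)\|\le4\lambda .$$
It follows that
$$\tfrac12\le\tfrac12|\det W_\sigma|\le|\det(A_tW_\sigma)|\le d!\,(4\lambda)^d .$$
So $|\det W_\sigma|=O(1)$. Since $2\cdot d!\le d^d$, the point $t$ is also thick.

Apply (F2) to each $K_\sigma$, and attach the resulting cones to a vertex of $\sigma$. Then (F1) gives (3). ∎

## 3. No formula is substantially shorter

**Proposition 2.** For every $x$, we have $\operatorname{len}(x+C)\gg\tau(C)$.

*Proof.* Take any formula (1) for $S(x+C;z)$. Let $\mathcal J$ index the terms whose vectors $b_{jk}$ form a basis of $\mathbb R^d$, and let $B_j$ be the matrix of that basis.

We first show that, for every $\xi\in\mathbb R^d$ orthogonal to none of the $v_s$ and $b_{jk}$,
$$\frac{\Delta}{\prod_s|\langle\xi,v_s\rangle|}\le\sum_{j\in\mathcal J}\frac1{\prod_k|\langle\xi,b_{jk}\rangle|}.\tag{5}$$

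Write $S(x+C;z)$ as a sum of $\Delta$ fractions $z^p/\prod_s(1-z^{v_s})$, with the $p$ in distinct classes modulo $V\mathbb Z^d$. In this formula and in (1), use
$$\frac1{1-z^b}=-\frac{z^{-b}}{1-z^{-b}}$$
to make all denominator vectors pair positively with $\xi$. The geometric series then converge absolutely near $z=e^{-\xi}$, so the two expansions agree coefficientwise.

The $\Delta$ series of the first formula have disjoint supports. Their union is therefore covered by the supports of the terms of (1). Sum $e^{-r\langle\xi,y\rangle}$ over these supports, multiply by $r^d$, and let $r\downarrow0$. A term outside $\mathcal J$ is supported on a translated cone of dimension less than $d$, so it contributes zero in the limit. This proves (5).

Now fix a thick $t$, and take $\xi=A_t^{-1}\gamma$ with $\gamma$ a standard Gaussian vector. Then $\langle\xi,v_s\rangle=2^{t_s}\gamma_s$, so the left side of (5) is at least $1/(2\prod_s|\gamma_s|)$.

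Raise (5) to the power $p=1/(2d)$, use subadditivity of $y\mapsto y^p$, and take expectations. Since $\mathbb E|\langle\gamma,y\rangle|^{-1/2}\asymp\|y\|^{-1/2}$, Hölder's inequality and then (2) give
$$1\ll\sum_{j\in\mathcal J}\prod_k\|A_t^{-T}b_{jk}\|^{-p}\ll\sum_{j\in\mathcal J}\|A_t^{-T}B_j\|^{-p}.\tag{6}$$

Fix $j$, and let $2^{r_s}$ be the norm of row $s$ of $V^{-1}B_j$. Then
$$\log\|A_t^{-T}B_j\|=\max_s(t_s+r_s).$$
Since $|\det B_j|\ge1$, we also have $\sum_s(t_s+r_s)\ge-\log d!$. So the maximum is bounded below, and for $k\ge0$ it is at most $k$ for only $O((k+1)^d)$ points $t$. Consequently
$$\sum_t\|A_t^{-T}B_j\|^{-p}=O(1).$$
Summing (6) over all thick $t$ gives $\tau(C)\ll|\mathcal J|$. ∎

**Proof of Theorem A.** Propositions 1 and 2 give parts 1 and 2, and show that $\operatorname{len}(x+C)\asymp\tau(C)$.

For part 3, choose $a\in(\mathbb F_\Delta^\times)^d$ uniformly at random. Choose $V$ with
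$$V^T\mathbb Z^d=\{y\in\mathbb Z^d:\langle a,y\rangle\equiv0\bmod\Delta\}.$$
Its columns are primitive, and $|\det V|=\Delta$.

Suppose that $2^{t_s}\ge4d$ for all $s$. The box $|y_s|<2^{t_s}/(4d)$ contains at most $(3/(4d))^d2^\ell\le9\Delta/32$ integer points. Each nonzero one is nonzero modulo $\Delta$, so it lies in the lattice with probability at most $1/(\Delta-1)$. Thus $t$ is thick with probability at least $1/2$. For large $\Delta$ there are $\gg\ell^{d-1}$ such $t$, so some $a$ gives $\tau(C)\gg\ell^{d-1}$. ∎

## 4. Counting in time $L^{d-1+o(1)}$

Writing out (3) can require $L^d$ bits. To save a factor of $L$, we store its terms implicitly and evaluate most of them at low precision.

### 4.1 Reduction to one Dedekind sum

Add $\epsilon^i$ to the right side of the $i$th inequality, for a sufficiently small $\epsilon=2^{-O(L)}$. This preserves the lattice points and makes the polytope $P$ simple or empty. It multiplies the bit length by $O(m)$.

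At the cost of a factor $\operatorname{poly}(m)$, we may therefore assume that $P$ is simple, that $L\ge3m$ is large, and that its at most $m^d$ vertex cones $x+C$ have $O(L)$-bit data.

For such a cone, put $\xi_s=\langle\xi,v_s\rangle$ and $Y=V^{-1}(\mathbb Z^d-x)\cap[0,1)^d$. With $B_k$ now denoting the Bernoulli polynomials, define for $r\in\mathbb Z_{\ge0}^d$
$$D_r=\sum_{y\in Y}\prod_s\frac{B_{r_s}(y_s)}{r_s!},\qquad F_k(\xi)=\sum_{|r|=k}D_r\prod_s\xi_s^{r_s-1}.$$
Summing over the fundamental parallelepiped gives
$$S(x+C;e^\xi)=(-1)^de^{\langle\xi,x\rangle}\sum_kF_k(\xi).$$
For $\xi$ orthogonal to no edge of $P$, Brion's theorem then gives
$$|P\cap\mathbb Z^d|=(-1)^d\sum_{x}\sum_{k=0}^d\frac{\langle\xi,x\rangle^{d-k}}{(d-k)!}F_k^{x}(\xi),\tag{7}$$
where the superscript indicates the vertex. Such a $\xi$ is found among $\operatorname{poly}(m)$ points of the moment curve.

On the other hand, (3) gives
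$$F_k(\xi)=\sum_{(\pm,W,t)}\pm\Psi_k(f,g),\qquad \Psi_k(f,g)=\sum_{|r|=k}\prod_j\frac{B_{r_j}(f_j)}{r_j!}g_j^{r_j-1}.\tag{8}$$
Here $f=\{-W^Tx\}$ is a vector of fractional parts, and $g_j=\langle\xi,u_j\rangle$.

**Lemma 3.** If $|r|\le d$ and $r$ has at most $k\ge1$ nonzero entries, then $D_r$ can be computed exactly in time $O^*(L^k)$.

*Proof.* Modulo $\mathbb Z^d$, the set $Y$ is a coset of the group $V^{-1}\mathbb Z^d/\mathbb Z^d$. Its projection to $k$ coordinates is a set of the same kind, and all fibres have the same size. The projected data are found with $O(1)$ extended gcd computations. So we may work in dimension $k$.

If $k=1$, the cone is already unimodular. Otherwise compute the $O(L^{k-1})$ labels by (F3), and hence all terms of (8).

Evaluate the polynomial $\xi_1\cdots\xi_kF_{|r|}(\xi)$ at the points $\xi_s=i_sK^{k-s}$, for $1\le i_s\le|r|+1$. For a sufficiently large $K=2^{O(L)}$, no $g_j$ vanishes at these points. Each value has a known denominator of $O(L)$ bits, so it suffices to add the terms in $O(L)$-bit fixed-point arithmetic and round. Interpolation recovers $D_r$. ∎

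Every multi-index $r$ occurring in (7) has a zero entry, except $\mathbf1=(1,\dots,1)$. The coefficient of $D_{\mathbf1}$ is $\pm1$ in (7), and it is $1$ in $F_d$.

By Lemma 3, it therefore suffices to compute, for each vertex, **one value of $F_d$ with error at most $L^{-d-1}$**. The evaluation point may depend on the vertex.

### 4.2 Implicit storage

Call two vectors *$b$-equivalent* if every affine form with integer coefficients of absolute value at most $2^b$ has the same sign ($+$, $0$ or $-$) at both. If $b$ is even and $\|z\|\le2^{b/2}$, then any $z'$ that is $b$-equivalent to $z$ satisfies $\|z-z'\|\le2^{-b/2}$.

**Lemma 4** (Frank–Tardos [FT], with fast reduction). Fix $k$. Given $z\in\mathbb Q^k$ of bit size $b'$, a $b$-equivalent vector of bit size $O_k(b)$ can be computed in time $(b+b')^{1+o(1)}$.

*Proof.* It suffices to treat linear forms and output an integer vector. For affine forms, apply this to $(1,z)$ and divide by the first coordinate.

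If $z=0$, output $0$. Otherwise scale so that $\|z\|=1$. By (F3), find an integer $1\le q\le2^{O_k(b)}$ and $p\in\mathbb Z^k$ with $\|qz-p\|<2^{-b}/(2k)$.

The vector $qz-p$ has fewer nonzero coordinates than $z$. Recursively replace it by an integer vector $z''$, and output $(k2^b\|z''\|+1)p+z''$. An admissible form has, at both the input and the output, its sign at $p$ if that is nonzero, and its sign at $z''$ otherwise. ∎

**Lemma 5.** In time $O^*(L^{d-1})$ one can list the terms of Proposition 1, with the matrices $W$ stored implicitly. For each term one can then compute:

- $W$ exactly, in time $O^*(L)$;
- $A_tW$ and $\{-W^Tx\}$ within $2^{-h}$, in time $O^*(h)$, for any $1\le h=O(L)$.

*Proof.* In the coordinates $p_k$, enclose $\Sigma$ in a cube with lowest corner $0$ whose side is a sufficiently large power of two of order $L$. Subdivide it dyadically down to unit cubes, discarding some cubes as described below.

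To each retained cube $Q$, with side $b$ and lowest corner $t_Q$, we associate a matrix $W_Q\in GL_d(\mathbb Z)$ such that
$$(A,f)=\big(A_{t_Q}W_Q,\ \{-W_Q^Tx\}\big)\quad\text{satisfies}\quad\|A\|\le2^{c_1b}.$$
We store only a $c_2b$-equivalent pair $(A',f')$ of bit size $O(c_2b)$, together with the transition matrix from the parent cube. The constant $c_1$ is chosen large, and then $c_2$ is chosen even and much larger. No implied constant in an exponent below depends on $c_2$. At the root, take $W_Q=I$.

*Passing to a child.* For an integer point $t\in Q$, let $E$ be the diagonal matrix with $A_t=EA_{t_Q}$. Its diagonal entries are powers of two between $2^{-b}$ and $2^b$.

Since $|\det A|\ge\frac12$, we have $\|A^{-1}\|\le2^{O(c_1b)}$. Also $\|A-A'\|\le2^{-c_2b/2}$. Hence the norms $w\mapsto\|EAw\|$ and $w\mapsto\|EA'w\|$ agree within a factor of $2$.

Take $t$ to be the lowest corner of a child. Compute a reduced basis $EA'T$ of $EA'\mathbb Z^d$, where $T\in GL_d(\mathbb Z)$. Discard the child if $\|EA'T\|>2^{c_1b/2-1}$. If the closed child contains a thick point, then $A_t\mathbb Z^d$ has a basis of norm $O(2^{b/2})$. So such a child is retained when $c_1$ is large.

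Assign to a retained child the matrix $W_QT$. Its data are $(EAT,\{T^Tf\})$, and
$$\|EAT\|\le2^{c_1b/2},\qquad\|T\|\le2^{O(c_1b)} .$$
Equivalence gives $\lfloor T^Tf\rfloor=\lfloor T^Tf'\rfloor$.

Consider an integer affine form in the child's data with coefficients at most $2^{c_2b/2}$. After multiplication by $2^b$, it is an integer affine form in $(A,f)$ with coefficients at most $2^{c_2b/2+O(c_1b)}\le2^{c_2b}$. Thus $(EA'T,\{T^Tf'\})$ is $c_2b/2$-equivalent to the child's data. Compress it by Lemma 4.

A cube of side $b$ costs $O^*(b)$. Since $d\ge2$, the total cost, summed over dyadic $b$, is
$$\sum_b O\big((L/b)^{d-1}\big)\,O^*(b)=O^*(L^{d-1}).$$

*Unit cubes.* Every active cell lies in a retained unit cube $Q$, because its vertices are thick. In the basis $W_Q$, the labels of the corners of $Q$ have coordinates bounded by $2^{O(c_1)}$. The comparisons that define these labels, including the tie-breaking rule, are sign tests of linear forms in $A$ with coefficients bounded by $2^{O(c_1)}$.

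So $A'$ determines the labels exactly, in this basis. From them and the sign of $\det A'$ we obtain the active cells, their signs, and the unimodular cones of (F2).

*Queries.* Given a term and $h$, go up to the smallest ancestor $Q$ of side $b\ge h$. Multiplying the transition matrices along the way gives $W=W_QT$ in time $O^*(b)$. Their bit sizes are bounded by a geometric sequence, so $\|T\|\le2^{O(c_1b)}$. As above, $(EA'T,\{T^Tf'\})$ approximates the required data within $2^{-b}$.

Going up to the root gives $W$ exactly. This also handles values of $h$ larger than the side of the root. ∎

### 4.3 The average precision is small

For a term $(\pm,W,t)$, the vectors $A_t^{-T}u_j$ are the rows of $(A_tW)^{-1}$, so they have norm $O(1)$. Let $y_j$ be the first coordinate of $A_t^{-T}u_j$. Let $h$ be the least positive integer such that $|y_j|\ge2^{-h}$ for all $j$. Put $h=L$ if there is no such integer below $L$.

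**Lemma 6.** The sum of $h$ over all terms is $O(L^{d-1})$.

*Proof.* Put $e=(d-1,-1,\dots,-1)$. If $h\ge2$, then $|y_j|<2^{1-h}$ for some $j$. For this $j$,
$$\|A_{t+ie}^{-T}u_j\|\ll2^{-i}\qquad(0\le i\le h/d).$$
By (2), there is an integer $c=O(1)$ such that $t+ie$ is not thick for $c\le i\le h/d$.

List the thick points on a line in direction $e$ as $t^0+i_ke$, with $i_1<i_2<\cdots$. A term attached to the $k$th point has $h\le d(i_{k+c}-i_k)$. For the last $c$ points, use $h\le L$ instead. So the line contributes $O(L)$.

Each line is determined by the numbers $t_s-t_d$ for $2\le s<d$, so there are $O(L^{d-2})$ lines. ∎

**Proof of Theorem B.** We evaluate (8) with $k=d$ at $\xi_s=K^{1-s}$, for a sufficiently large $K=2^{O(L)}$. Then no $g_j$ vanishes, and
$$2^{t_1}g_j=y_j+O(2^\ell/K).$$
The function $\Psi_d$ is homogeneous of degree zero in $g$.

If $h<L$, the derivatives of $\Psi_d$ within distance $2^{-h-1}$ of $(f,y)$ are bounded by $2^{O(h)}$. So $O(h+\log L)$ bits of $f$ and $y$ determine the term within $L^{-3d}$. Lemma 5 supplies these bits in time $O^*(h)$. We need not know $h$ in advance: double the precision until it certifies a lower bound on all $|y_j|$, or reaches $L$.

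If $h=L$, recover $W$ exactly and evaluate the term directly, in time $O^*(L)$.

By Lemma 6, the total time is $O^*(L^{d-1})$. The total error is $O(L^{d-1}L^{-3d})\le L^{-d-1}$. By Section 4.1, this determines the integer (7). ∎

## 5. Hardness

This section is independent of Sections 2–4. Throughout it, $d\ge3$.

A *congruence system* is a nonempty list of constraints on an unknown $k\in\mathbb Z^{d-1}$, each of the form
$$\langle e_\kappa,k\rangle\bmod q_\kappa\in\mathcal R_\kappa,\qquad\text{where }\gcd(q_\kappa,d)=1\text{ and }\varnothing\ne\mathcal R_\kappa\subseteq\mathbb Z/q_\kappa .$$
It comes with an integer $n\ge2$ such that, if it is solvable, it has a solution in $[0,n]^{d-1}$. Put $N=\sum_\kappa q_\kappa+\lceil\log n\rceil$.

**Proposition 7.** Solvability of a congruence system can be decided by counting the lattice points in $O(1)$ rational $d$-simplices. The reduction, including the construction of the simplices, takes time $O(nN^\gamma)$, where $\gamma$ is an absolute constant.

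We will construct a lattice in a number field whose elements of smallest norm correspond to solutions. These elements then dominate the Fourier expansion of a signed lattice-point count.

### 5.1 Moduli

Number the pairs $(\kappa,\rho)$ with $\rho\in\mathcal R_\kappa$ by $\nu=1,\dots,J$. Write $q_\nu,e_\nu,\rho_\nu$ for their data. With $\varphi$ denoting Euler's function, put
$$G=\sum_\kappa\varphi(dq_\kappa),\qquad Z=(2J)^G .$$
Choose an even integer $B$ with the following properties:

- $B$ is divisible by every $dq_\nu$;
- $B$ is divisible by $\nu^E-\nu'^E$ whenever $\nu\ne\nu'$ and $E=dq_\nu q_{\nu'}$;
- $B\ge Z^{4d}$ and $B\ge(nN)^{c_0}$.

We can arrange $\log B=O(N^5)$. The constant $c_0$ depends on $d$ and is chosen last. It ensures that $B$, and all the larger parameters below, are sufficiently large.

With $\Phi$ denoting cyclotomic polynomials, put
$$\zeta_\nu=\nu B,\qquad M_\nu=\Phi_{dq_\nu}(\zeta_\nu),\qquad M=\prod_\nu M_\nu .$$
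Then $M_\nu\equiv1\pmod B$. A prime factor of $M_\nu$ therefore does not divide $dq_\nu$, and $\zeta_\nu$ has order exactly $dq_\nu$ modulo that prime. Hence
$$\zeta_\nu^j-1\ \text{ is zero modulo }M_\nu\text{ if }dq_\nu\mid j,\text{ and is invertible otherwise}.\tag{9}$$
A common prime factor of $M_\nu$ and $M_{\nu'}$ would divide $B^E(\nu^E-\nu'^E)$, and hence $B$. So the $M_\nu$ are pairwise coprime.

For $k\in\mathbb Z^{d-1}$, put
$$m_k=\prod\{M_\nu:\langle e_\nu,k\rangle\not\equiv\rho_\nu\bmod q_\nu\}.$$
The quotient $M/m_k$ has one factor $M_\nu$ for each constraint that $k$ satisfies. Moreover, $M_\nu$ is within a factor $(2J)^{\varphi(dq_\nu)}$ of $B^{\varphi(dq_\nu)}$. Setting $\mu=MZ/B^G\le M$, we obtain
$$\begin{aligned}\mu/Z^2\le m_k&\le\mu&&\text{if }k\text{ is a solution},\\ m_k&\ge\mu B/Z^2\ge\mu\sqrt B&&\text{otherwise}.\end{aligned}\tag{10}$$

### 5.2 A number field

Work modulo one $M_\nu$, and suppress the index $\nu$. Put $\omega=\zeta^d$. Extend the vector $e$ by a last coordinate $e_d=0$, and choose an integer $g$ with $dg+\sum_je_j\equiv0\pmod q$. Define
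$$\lambda_j=\zeta^q\omega^{e_j+g}\qquad(1\le j\le d).$$
Then $\prod_j\lambda_j=1$ and $\lambda_j/\lambda_d=\omega^{e_j}$. The exponent of $\zeta$ in $\lambda_j$ is not divisible by $d$, so $1-\lambda_j$ is invertible by (9).

Choose residues $a_j^0$ modulo $BM$ that equal $1$ modulo $B$ and equal $(1-\lambda_j)^{-1}$ modulo each $M_\nu$. Choose an integer $c$ with
$$c\equiv(-1)^{d+1}\prod_ja_j^0\pmod{BM},\qquad (BM)^{2d}\le c\le2(BM)^{2d},$$
and put $T=c^{d+1}$. Since $c$ is coprime to $BM$, we can choose
$$a_j\in[jT,\ jT+cBM),\qquad a_j\equiv a_j^0\pmod{BM},\qquad c\mid a_j .$$
Note that $\log T=O(N^2\log B)$. Define
$$f(X)=\prod_{j=1}^d(X-a_j)+c .$$

The polynomial $f$ changes sign between $a_s-1$ and $a_s+1$. So it has $d$ real roots $\theta_s$, and they satisfy
$$|a_j-\theta_s|\asymp T\quad(j\ne s),\qquad |a_s-\theta_s|\asymp cT^{1-d}.\tag{11}$$
It is irreducible. Indeed, a proper monic integer factor vanishing at $\theta_s$ would take at $a_s$ a nonzero integer value of size $O(c/T)$.

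Let $\theta$ be a root and $\mathcal O=\mathbb Z[\theta]$. We identify $v\in\mathbb Q(\theta)$ with its vector of conjugates $(v_1,\dots,v_d)\in\mathbb R^d$, and write $\mathrm Nv=\prod_sv_s$.

The elements $\epsilon_j=a_j-\theta$ have norm $c$, and their product is $\pm c$. Each $\epsilon_j$ divides $c$ in $\mathcal O$, and $c$ divides $\epsilon_i-\epsilon_j$. Hence the $\epsilon_j$ divide one another, and
$$\eta_j=\epsilon_j/\epsilon_d\qquad(1\le j<d)$$
are units of $\mathcal O$ of norm $1$. Write $\eta^k=\prod_j\eta_j^{k_j}$.

We have $f(0)\equiv0\pmod{BM}$. Since $a_j-1\equiv\lambda_ja_j$ modulo each $M_\nu$, we also have $f(1)\equiv0\pmod M$. So $\theta\mapsto0$ and $\theta\mapsto1$ define ring homomorphisms $\chi_0:\mathcal O\to\mathbb Z/BM$ and $\chi_1:\mathcal O\to\mathbb Z/M$. They satisfy
$$\chi_0(\eta^k)\equiv1\pmod B,\qquad \chi_1(\eta^k)\equiv\omega_\nu^{\langle e_\nu,k\rangle}\chi_0(\eta^k)\pmod{M_\nu}.\tag{12}$$

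Define the lattice
$$\Lambda=\{v\in\mathcal O:\chi_1(v)\equiv\omega_\nu^{\rho_\nu}\chi_0(v)\bmod M_\nu\text{ for all }\nu\}.$$
It has index $M$ in $\mathcal O$, so its covolume is $\asymp MT^{d(d-1)/2}$. By (9) and (12), for every integer $m$,
$$m\eta^k\in\Lambda\iff m_k\mid m.\tag{13}$$

**Lemma 8.**

(a) Every $v\in\mathcal O$ with $|\mathrm Nv|<c$ is an integer multiple of some $\eta^k$.

(b) A box $\{|v_s|\le b_s\}$ with $\prod_sb_s\le2^dc$ contains at most one element of the form $\eta^k$.

*Proof.* Suppose that $y\in\mathcal O$ has degree $e<d$ as a polynomial in $\theta$. Its leading coefficient is a nonzero integer, and it equals the divided difference at any $e+1$ of the $\theta_s$. Hence
$$\text{at least }d-e\text{ conjugates of }y\text{ satisfy }|y_s|\gg T^e.\tag{14}$$

For (b), the quotient of two such elements has all conjugates at most $2^dc$ in absolute value. By (14) it has degree zero, so it is $\pm1$. By (12) it is $1$.

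For (a), let $v\ne0$, and consider the elements $y=v\eta^k\epsilon_d^l$ with $0\le l<d$. They lie in $\mathcal O$ and satisfy $|\mathrm Ny|<c^d$. Since $\epsilon_d^d=\pm c\prod_j\eta_j^{-1}$, multiplication by any $\epsilon_j$ preserves this set up to rational factors.

Let $x_1\ge\dots\ge x_d$ be the numbers $|y_s|/|\mathrm Ny|^{1/d}$ in decreasing order. They are unchanged by rational factors. Choose $y$ to minimize $x_1$, which is possible because $\mathcal O$ is discrete.

Put $U=T/c^{1/d}$, and let $1\le i<d$. Multiply $y$ by the $\epsilon_s$ corresponding to its $i$ largest conjugates. By (11), this multiplies $x_1,\dots,x_i$ by factors $\asymp U^{i-d}$, which are less than $1$. It multiplies the others by factors $\asymp U^i$. Minimality therefore gives
$$x_{i+1}\gg x_1T^{-i}.$$

If $y$ has degree $e$, then (14) gives $x_1,\dots,x_{d-e}\gg T^e/c$. Hence
$$1=\prod_ix_i\gg(T^e/c)^d\prod_{i=d-e}^{d-1}T^{-i}=c^{-d}\,T^{e(e+1)/2}.$$
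Since $T=c^{d+1}$, this forces $e=0$, so $y\in\mathbb Z$.

If $l\ge1$, then $v$ is a unit times $(y/c)\epsilon_d^{d-l}$. The polynomial $\epsilon_d^{d-l}$ has degree less than $d$ and leading coefficient $\pm1$, so $y/c\in\mathbb Z$. This gives $|\mathrm Nv|\ge c$, a contradiction. Thus $l=0$ and $v=y\eta^{-k}$. ∎

### 5.3 A signed count

Let $\Gamma$ be the dual of $\Lambda$ under the trace form, which is the standard inner product on $\mathbb R^d$. Since $\Gamma\subseteq(Mf'(\theta))^{-1}\mathcal O$, its nonzero elements satisfy $|\mathrm Ny|\ge T^{-O(1)}$.

Let $\phi\in\mathbb Q(\theta)$ be defined by $\operatorname{Tr}(\phi\,p(\theta))=p(0)$ for polynomials $p$ of degree less than $d$. Lagrange interpolation gives $|\phi_s|\asymp1$. For $v\in\mathcal O$ we have $\operatorname{Tr}(\phi v)\equiv\chi_0(v)\pmod B$.

The unit $\beta^{(s)}=\prod_j(\epsilon_j/\epsilon_s)$ has the form $\eta^k$. By (11), all its conjugates except the $s$th have absolute value at most $1/T$. For a large integer constant $c_3$ and a much larger one $c_4$, put
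$$R_s=\tfrac12\big|\phi_s(\beta^{(s)}_s)^{c_3n}\big|,\qquad\delta=T^{-c_4n}.$$
Define
$$h(y)=\prod_s\operatorname{sgn}(y_s)\,\mathbf 1_{|y_s|\le R_s},\qquad \mathcal S=\sum_{y\in\Gamma+\phi/B}h(y).$$

The $\delta$-neighbourhood of the discontinuities of $h$ is covered by $3d$ boxes of volume $O(\delta\max_sR_s^{d-1})$. By the lower bound on norms in $\Gamma$, each box contains at most one point of $\Gamma+\phi/B$. Consequently:

> (∗) A bounded change of $h$ within this neighbourhood changes $\mathcal S$ by $O(1)$.

Convolve $h$ in each coordinate with the triangular probability density on $[-\delta,\delta]$. The Fourier transform of the result vanishes at $0$. At $v\in\Lambda\setminus\{0\}$ it equals $(2/(\pi i))^d\psi(v)/\mathrm Nv$, where
$$\psi(v)=\prod_s\sin^2(\pi R_sv_s)\Big(\frac{\sin\pi\delta v_s}{\pi\delta v_s}\Big)^2\in[0,1].$$
Apply Poisson summation and (∗), and pair $v$ with $-v$. This gives
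$$|\mathcal S|=(2/\pi)^d\operatorname{covol}(\Lambda)\,|X|+O(1),\qquad X=\sum_{v\in\Lambda\setminus\{0\}}\frac{\psi(v)}{\mathrm Nv}\operatorname{cs}\frac{2\pi\chi_0(v)}B,\tag{15}$$
where $\operatorname{cs}=\cos$ for even $d$ and $\operatorname{cs}=\sin$ for odd $d$.

**Lemma 9.** If the system is solvable, then $X\gg\mu^{-d}B^{-1}$. Otherwise $|X|\ll\mu^{-d}B^{-5/4}$.

*Proof.* Divide the sum into shells $2^{l_s-1}<|v_s|\le2^{l_s}$, indexed by $l\in\mathbb Z^d$. The $s$th factor of $\psi$ is at most $\min\big(1,(\pi R_sv_s)^2,(\pi\delta v_s)^{-2}\big)$. So, for large $c_0$,
$$\sum_{\text{shells}}\sup\psi\ll(n\log T)^d\le B^{1/4}.\tag{16}$$
Call a set of terms *negligible* if the sum of $1/|\mathrm Nv|$ over its terms in each shell is $O(\mu^{-d}B^{-3/2})$. By (16), a negligible set contributes $O(\mu^{-d}B^{-5/4})$ to $X$.

*Terms with $|\mathrm Nv|\ge c$ are negligible.* A shell containing such a term has $Y=\prod_s2^{l_s}\ge c$. Cover it by $O(Y/c)$ axis-parallel boxes of volume less than $c$. By Lemma 8, the differences of lattice points in one box are multiples $m\eta^k$ of a single unit, with $|m|<c^{1/d}$. So the shell contains $O(Yc^{1/d-1})$ lattice points, each with $|\mathrm Nv|\gg Y$. Finally,
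$$c^{1/d-1}\le c^{-1/2}\le\mu^{-d}B^{-2}.$$

*The remaining terms.* By Lemma 8 and (13), these have $v=\pm jm_k\eta^k$ with $j\ge1$, and each shell involves only one unit $\eta^k$. Since $m_k\equiv1\pmod B$, such a term equals
$$\frac{\psi(v)\operatorname{cs}(2\pi j/B)}{(jm_k)^d}.\tag{17}$$

If the system is unsolvable, (10) gives $m_k^{-d}\le\mu^{-d}B^{-3/2}$ for every $k$. So all these terms are negligible, which proves the second assertion.

Suppose that the system is solvable. The terms (17) with $j\le B/4$ are nonnegative. Those with $j>B/4$ are negligible, because
$$\sum_{j>B/4}(jm_k)^{-d}\ll Z^{2d}\mu^{-d}B^{1-d}\le\mu^{-d}B^{-3/2}.$$

It remains to exhibit one large term. Take a solution $k\in[0,n]^{d-1}$ and put $v=m_k\eta^k$. Then $\mathrm Nv\le\mu^d<c$ and $\|v\|\le T^{O(n)}$.

The integer $\operatorname{Tr}\big(\phi v(\beta^{(s)})^{c_3n}\big)$ is $1$ modulo $B$, so it is odd. For large $c_3$ it differs from $\pm2R_sv_s$ by at most $\frac12$. Hence $\sin^2(\pi R_sv_s)\ge\frac12$ for every $s$. For large $c_4$ it follows that $\psi(v)\gg1$. This term is therefore $\gg\mu^{-d}B^{-1}$, and it dominates the negligible ones. ∎

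**Proof of Proposition 7.** We have $\operatorname{covol}(\Lambda)\mu^{-d}B^{-5/4}\gg1$. By (15) and Lemma 9, solvability is decided by comparing $|\mathcal S|$ with
$$MT^{d(d-1)/2}\mu^{-d}B^{-9/8},$$
and it suffices to know $\mathcal S$ within $O(1)$.

A basis of $\Gamma$, expressed in powers of $\theta$, is computed in time polynomial in $N$. In this basis, $\mathcal S$ is, up to $O(1)$, a signed sum of the numbers of points of $\mathbb Z^d$ in $2^d$ closed parallelepipeds.

Replace the $\theta_s$ in their defining inequalities by rational approximations with $O(n\log T)$ bits. By (∗), this changes the signed count by $O(1)$. One may use the approximations
$$\operatorname{Tr}\big(\theta(\beta^{(s)})^j\big)\big/\operatorname{Tr}\big((\beta^{(s)})^j\big),\qquad j=O(n).$$
Repeated squaring and fast multiplication compute them in time quasi-linear in $n\log T$.

Split each rational parallelepiped into $d!$ half-open simplices by ordering its coordinates. After clearing denominators, replace each strict inequality $\langle a,z\rangle<b$ by $\langle a,z\rangle\le b-1$. Since $\log T=O(N^7)$ and $\log n\le N$, the stated time bound follows. ∎

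### 5.4 Proof of Theorem C

*Part 1.* Take a $w$-CNF formula on $u$ variables, with $u$ large, and put $g=\lceil2\log u\rceil$. Split the variables into $\lceil u/g\rceil$ groups of size at most $g$, and distribute the groups evenly among $d-1$ blocks. Give each group its own prime in $(2^g,2^{g+1})$. Chebyshev's estimates show that there are enough primes.

For a group in block $j$, let the last $g$ bits of the least nonnegative residue of $k_j$ modulo its prime encode an assignment of that group. A clause is then a condition on at most $w$ residues modulo distinct primes. By the Chinese remainder theorem, it is one constraint of a congruence system, with modulus at most $2^{(g+1)w}$.

Every assignment is represented in $[0,n]^{d-1}$, where $n$ is the largest product of the primes of a block. Thus
$$n=2^{u/(d-1)+o(u)},\qquad N=u^{O(w)}.$$
Suppose that counting takes time $O(L^{d-1-\varepsilon})$, where we may assume $\varepsilon<1$. By Proposition 7, $w$-SAT can then be solved in time $2^{(1-\varepsilon/(d-1)+o(1))u}$ for every $w$. This contradicts SETH.

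*Part 2.* We reduce from finding a clique of size $d-1$ in a graph with $u\ge d$ vertices. Choose $d-1$ distinct primes in $(u,2^du)$. Let the residue of $k_j$ modulo the $j$th prime name a vertex. For each pair of indices, impose one constraint saying that the two residues name adjacent vertices.

Then $n$ and $N$ are $O(u^2)$, so Proposition 7 is a fixed-parameter reduction with an absolute exponent. The clique problem is W[1]-hard, and under ETH it has no algorithm with running time $f(d)u^{o(d)}$ [CHKX]. ∎

## 6. Two consequences

**Corollary 10 (denumerants).** Fix $d\ge3$. The number of nonnegative integer solutions of $a_0z_0+\dots+a_dz_d=b$, with positive $L$-bit integer data, can be computed in time $L^{d-1+o(1)}$. Under SETH this exponent is optimal. The problem is W[1]-hard in $d$.

*Proof.* For the upper bound, parametrize the integer solutions by extended gcds and apply Theorem B.

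Conversely, take a simplex $Ax\le b$ with $A\in\mathbb Z^{(d+1)\times d}$. A unimodular change of variables makes the top $d\times d$ block of $A$ lower triangular, with determinant $\Delta\ne0$. Let $E$ have ones in the positions $(j+1,j)$ and zeros elsewhere. For a sufficiently large even multiple $K=2^{O(L)}$ of $\Delta$, the system
$$(KA+E)x\le Kb+\tfrac K2\mathbf1$$
defines a simplex with the same lattice points.

The top and bottom maximal minors of $KA+E$ are $K^d\Delta$ and an integer congruent to $1$ modulo $K$. They are coprime. So the columns generate $a^\perp\cap\mathbb Z^{d+1}$, where $a$ is the primitive positive linear dependence among the rows. The slack vectors of the lattice points are therefore exactly the nonnegative integer solutions of
$$\langle a,z\rangle=\big\langle a,Kb+\tfrac K2\mathbf1\big\rangle .$$
Now apply Theorem C. ∎

Finally, we return to the problem of [B2, BBV, BBDKV]. Write
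$$|nP\cap\mathbb Z^d|=\sum_jE_j(P;n)\,n^j,$$
with coefficients periodic in $n$. In the next statement, the implied constants are absolute.

**Corollary 11 (highest Ehrhart coefficients).** Let $P$ be a rational simplex of arbitrary dimension $d$, and let $P$ and $n$ have $L$-bit data. Then $E_d(P;n),\dots,E_{d-k}(P;n)$ can be computed in time $f(k)\,d^{O(k)}L^{k+O(1)}$ for $k\ge1$. The problem is W[1]-hard in $k$. Under SETH, for $k\ge3$, it cannot be solved in time $O(L^{k-1-\varepsilon})$, even when $d=k$.

*Proof.* Apply (7) to $nP$. Since $F_j^{nx}$ is periodic in $n$,
$$E_{d-j}(P;n)=(-1)^d\sum_x\frac{\langle\xi,x\rangle^{d-j}}{(d-j)!}F_j^{nx}(\xi).$$
For $j\le k$, this involves $d^{O(k)}$ sums $D_r$ with $|r|\le k$. A polynomial-time Hermite normal form computation projects each of them to dimension at most $k$, with data of $d^{O(1)}L$ bits. The proof of Lemma 3 then applies, with constants depending only on $k$.

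For the lower bounds, take $d=k$ and $n=1$. The sum of the coefficients is then $|P\cap\mathbb Z^d|$, and Theorem C applies. ∎
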